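\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Optimal Strong Approximations for Markov Chains\\ Converging to Multidimensional Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Markov chain with time step $1/n$ converges weakly to a diffusion if its first two conditional moments match the coefficients. We show that the convergence takes place at the Koml\'os--Major--Tusn\'ady rates. For smooth uniformly elliptic coefficients, in any dimension, the paths can be coupled at uniform distance of order $n^{-1/2}\ln n$ under exponential moments, and of order $n^{1/p-1/2}$ under moments of order $p>2$. Both rates are optimal. The innovations need not have a density, and their law may depend on the past in an arbitrary way. The proof combines a parametrix expansion with a coupling of time-reversed diffusions.
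\end{abstract}

\section{Introduction}

The subject of this paper is the accuracy with which a Markov chain can be coupled with its limiting diffusion. Let $Y$ solve
\begin{equation}\label{sde}
\mathrm dY_t=b(Y_t)\dd t+\sigma(Y_t)\dd W_t,\qquad Y_0=x_0\in\R^d,\qquad \sigma=a^{1/2}.
\end{equation}
Put $h=1/n$ and consider a sequence, adapted to a filtration $(\F_k)$, of the form
\begin{equation}\label{chain}
X_{kh}=X_{(k-1)h}+h\,b_k+\sqrt h\,\zeta_k,\qquad X_0=x_0,\qquad 1\le k\le n .
\end{equation}
Here $b_k$ is $\F_{k-1}$-measurable and, given $\F_{k-1}$, the innovation $\zeta_k$ has mean zero and covariance matrix $a_k$. Between grid points $X$ is interpolated linearly. If $b_k$ and $a_k$ are close to $b(X_{(k-1)h})$ and $a(X_{(k-1)h})$ and large steps are rare, then $X$ converges weakly to $Y$, see \cite[Chapter 11]{SV}. We measure the speed by
$$
\W_q(X,Y)=\inf\Big\|\sup_{0\le t\le1}|X_t-Y_t|\Big\|_q ,
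$$
where the infimum runs over all couplings and $\|\cdot\|_q$ is the $L^q$ norm.

For random walks the answer is classical. The error is of order $n^{-1/2}\ln n$ under exponential moments and $n^{1/p-1/2}$ under moments of order $p$. This goes back to Koml\'os, Major and Tusn\'ady \cite{KMT}, and was extended by Sakhanenko \cite{Sak} and, to $d\geq2$, by Einmahl \cite{Ein} and Zaitsev \cite{Zai}. There are versions for sums of weakly dependent variables \cite{BLW,MR} and for density dependent chains with vanishing noise \cite{Kur}. We ask whether the same rates hold for \eqref{chain}, where the law of each step depends on the whole accumulated sum.

The results that we know for this problem give smaller powers of $n$. In dimension one, embeddings by stopping times lead to the exponent $1/4$, see \cite{Str,Kie} for martingales and random walks and \cite{AKU} for chains approximating diffusions. In several dimensions Kifer \cite{Kif} obtained a small positive exponent. Faster rates are known for the Euler scheme with Gaussian innovations \cite{AJK,Dav,CG}, where the noise itself does not have to be approximated. Recently Konakov, Kucher and Mammen \cite{KKM} coupled a chain and a diffusion so that they coincide on a coarser grid with high probability, and bounded the oscillations between the grid points. This strategy cannot pass the exponent $1/4$ in general. Indeed, a walk with non-zero third moment can be told from Brownian motion by its empirical skewness on any uniform grid of mesh $o(n^{-1/2})$.

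We prove that the rates for random walks do hold for \eqref{chain}, in every dimension, when $b$ and $a$ are smooth and $a$ is elliptic. Only the first two conditional moments of the innovations have to be regular. For $b=0$ and $a=I$ this gives an approximation with error $O(\ln n)$ for martingales with constant conditional covariance, which to our knowledge is new even for $d=1$. Irregular or degenerate coefficients, which some of the papers above allow, are not treated here.

Our starting point is the work of Konakov, Mammen and Huang \cite{KMH} on Robbins--Monro procedures, which builds on \cite{KM}. They compare transition densities by parametrix expansions, add up the errors along a telescoping sum of hybrid laws, and read the outcome as a coupling. We keep these three steps but change the quantity that is compared. In place of the densities we estimate their logarithmic gradients, which determine the drifts of the time-reversed processes. This lets us replace one step of the chain by one step of the diffusion while moving the path, at time $t$ after that step, by only about $h^{3/2}/t$. The harmonic sum of these displacements is $\sqrt h\ln n$.

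Two other ideas are borrowed. Replacing one summand at a time in a transport distance was used by Zhai \cite{Zhai} for the central limit theorem. Couplings through drifts that are logarithmic gradients go back to F\"ollmer \cite{Fol}, and were applied to the central limit theorem by Eldan, Mikulincer and Zhai \cite{EMZ}.

Section 2 contains the results and the main steps of the argument, and Section 3 the proofs. We take $n\ge3$ and write $\ell=\ln n$. The letters $c$ and $C$ stand for positive constants that may change at each occurrence. They depend only on $d$, on the exponents $p,q$ and on the bounds in the assumptions. For matrices, $|\cdot|$ is the operator norm.

\section{Main Results}

\subsection{Assumptions and outline}

Fix $\Lambda\ge2$. We use the following conditions, the last three almost surely for all $k$.
\begin{itemize}
\item[(A1)] The functions $b$ and $a$ are bounded, have bounded derivatives of all orders, and $a\ge\Lambda^{-1}I$.
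\item[(A2)] For some number $\delta\le1/(2\Lambda)$, which may depend on $n$,
$$|b_k-b(X_{(k-1)h})|+|a_k-a(X_{(k-1)h})|\le\delta .$$
\item[(A3)] $\E[\exp(|\zeta_k|/\Lambda)\mid\F_{k-1}]\le\Lambda$.
\item[(A3$_p$)] $\E[|\zeta_k|^p\mid\F_{k-1}]\le\Lambda$, where $p>2$.
\end{itemize}
Unless stated otherwise, (A1) and (A2) are in force. The Euler scheme driven by centred innovations with identity covariance satisfies (A2) with $\delta=0$. Chains on a lattice of mesh $\sqrt h$ typically satisfy it with $\delta=O(\sqrt h)$. The Markov property is not required.

Subsection \ref{s:red} reduces the problem to chains whose moments match exactly, and Subsection \ref{s:main} states the main theorem. Subsection \ref{s:par} gives the density estimate for one step. Subsection \ref{s:comp} turns it into a coupling.

\subsection{Approximation of the chain by a normalised modification}\label{s:red}

Let $\tau\ge1$. A \emph{normalised chain with parameter $\tau$} is a linearly interpolated sequence
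$$
\bar X_{kh}=\bar X_{(k-1)h}+h\,b(\bar X_{(k-1)h})+\sqrt h\,\sigma(\bar X_{(k-1)h})\,\xi_k,\qquad\bar X_0=x_0,
$$
with adapted innovations such that
\begin{equation}\label{norm}
\E[\xi_k\mid\F_{k-1}]=0,\quad \E[\xi_k\xi_k^\top\mid\F_{k-1}]=I,\quad
\E\big[|\xi_k|^2e^{|\xi_k|/\tau}\mid\F_{k-1}\big]\le\Lambda_1 .
\end{equation}
Constants may depend on $\Lambda_1$, but never on $\tau$. We put $\eps=\tau\sqrt h$.

\begin{proposition}\label{p:red}
There is a constant $\Lambda_1$ such that the following holds.

(i) Under (A3) there is a normalised chain with $\tau=C$ such that, for each $q\ge2$, $\|\sup_{t\le1}|X_t-\bar X_t|\|_q\le C\delta$.

(ii) Under (A3$_p$) and for $n\ge C$ there is a normalised chain with $\tau=Cn^{1/p}/\ell$ such that $\|\sup_{t\le1}|X_t-\bar X_t|\|_p\le C(\delta+n^{1/p-1/2})$.
\end{proposition}

The proof is in Subsection \ref{s:pred}. Passing from power moments to an exponential moment with a large parameter is a device of Sakhanenko.

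\subsection{Main result}\label{s:main}

\begin{theorem}\label{t:main}
(i) Under (A3), for every $q\ge1$,
$$\W_q(X,Y)\le C\Big(\frac{\ln n}{\sqrt n}+\delta\Big).$$
(ii) Under (A3$_p$),
$$\W_p(X,Y)\le C\big(n^{1/p-1/2}+\delta\big).$$
\end{theorem}

For large $n$ the theorem follows from Proposition \ref{p:red}, Theorem \ref{t:comp} below and the triangle inequality. For bounded $n$ it holds because both processes have bounded moments.

In particular, under (A3) with $\delta=O(n^{-1/2})$ we have $|\E F(X)-\E F(Y)|\le Cn^{-1/2}\ln n$ for all path functionals $F$ that are $1$-Lipschitz for the uniform norm. The next result shows that neither rate can be improved, whatever the diffusion.

\begin{proposition}\label{p:low}
(i) If $|\zeta_k|\le\Lambda$ for all $k$, then $\W_1(X,Y)\ge cn^{-1/2}\ln n$ for $n\ge C$.

(ii) For $p>2$ and $n\ge C$ there is a Markov chain with $\delta=0$ and $\E[|\zeta_k|^p\mid\F_{k-1}]\le C$ such that $\W_1(X,Y)\ge cn^{1/p-1/2}$.
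\end{proposition}

For constant coefficients the method also gives an almost sure statement.

\begin{corollary}\label{c:mart}
Let $M_k=\zeta_1+\dots+\zeta_k$, $k\ge1$, be a martingale in $\R^d$ whose increments have conditional covariance $I$ and satisfy (A3). On an extension of the probability space there is a standard Brownian motion $B$ such that $|M_k-B_k|=O(\ln k)$ almost surely.
\end{corollary}

Unbounded coefficients can be handled by truncation.

\begin{corollary}\label{c:loc}
In place of (A1), suppose that $b$ and $a$ are smooth, that $a$ is positive definite and that $Y$ does not explode. For every ball, suppose that (A2) with $\delta=O(n^{-1/2}\ln n)$ and (A3) hold whenever $X_{(k-1)h}$ lies in the ball, with constants depending on the ball. Then for every $\eta>0$ there is $C_\eta$ such that, for all large $n$, some coupling satisfies
$$\PP\Big(\sup_{t\le1}|X_t-Y_t|>C_\eta n^{-1/2}\ln n\Big)\le\eta .$$
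\end{corollary}

These three statements are proved in Subsection \ref{s:rest}.

\subsection{The parametrix method and a local limit theorem for one step}\label{s:par}

Let $p_t(x,y)$ be the transition density of \eqref{sde} and let $L$ be the generator, acting on $x$. The parametrix method starts from an explicit approximation $\tilde p$ with defect $H=(L-\partial_t)\tilde p$ and uses the series
\begin{equation}\label{series}
p=\tilde p+\sum_{m\ge1}\tilde p\otimes H^{\otimes m},\qquad
(f\otimes g)_t(x,y)=\int_0^t\!\!\int f_s(x,z)g_{t-s}(z,y)\dd z\dd s .
\end{equation}
We need relative errors far into the tails. For $\tilde p$ we therefore take the approximation of Minakshisundaram and Pleijel \cite{MP}, which is transported along the geodesics of the metric $a^{-1}$. The resulting estimate is classical on compact manifolds, see \cite{MS,Lud}. The uniform version on $\R^d$ is proved in Subsection \ref{s:pheat}.

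\begin{lemma}\label{l:heat}
The density $p$ is continuous and positive, and $|D_y^jp_t(x,y)|\le Ct^{-d/2-j}$ for $j\le2$ and $t\le1$. There is $\kappa>0$ such that, for $t\le\kappa$ and $|x-y|\le\kappa$,
$$p_t(x,y)=t^{-d/2}\exp\big(-\psi_t(x,y)/t\big),$$
where the derivatives of $\psi_t$ in $(x,y)$ up to order four are bounded by $C$, and
$$
|\psi_t|\le C(|x-y|^2+t),\qquad
|\nabla_{x,y}\psi_t|+|D_y^2\psi_t-a(y)^{-1}|\le C(|x-y|+t).
$$
\end{lemma}

Given a normalised chain, let $Z^k$ be the \emph{hybrid path} that equals $\bar X$ on $[0,kh]$ and afterwards solves the equation in \eqref{sde} with an independent Brownian motion. Thus $Z^0$ has the law of $Y$, and $Z^n=\bar X$ on $[0,1]$. By conditioning, the comparison of $Z^k$ with $Z^{k-1}$ reduces to that of $Z^1$ with $Z^0$, started at an arbitrary point $x$.

Fix $q\ge2$. We choose a large constant $A$, and then a constant $K$ that is large in terms of $A$. The constants $c,C$ do not depend on $A$ and $K$, while $C'$ may. Put
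$$t_-=K\eps^2\ell,\qquad t_+=\frac1{K\ell},\qquad r_t=\sqrt{A\ell t}.$$
Whenever these symbols are used we assume that $K\eps\ell\le1$, so that $t_-\le t_+$. For $t\ge t_-$,
\begin{equation}\label{scales}
h\le\eps^2\le\frac tK,\qquad \frac{\eps r_t}{t}\le\sqrt{A/K},\qquad \frac{r_t}{\eps}\ge\sqrt{AK}\,\ell .
\end{equation}
For $t\le t_+$ we have $r_t\le\sqrt{A/K}$.

Let $\mu_t$ be the density of $Z^1_{h+t}$ and $\mu'_t=p_{t+h}(x,\cdot)$ the density of $Z^0_{h+t}$, both paths being started at $x$.

\begin{proposition}\label{p:llt}
For $t_-\le t\le t_+$ and $|y-x|\le r_t$,
$$|\nabla\ln\mu_t(y)-\nabla\ln\mu'_t(y)|\le Ch\eps\,\frac{|y-x|^2+t}{t^3}.$$
\end{proposition}

The proof is in Subsection \ref{s:pllt}.

\subsection{Comparison of the normalised chain with the diffusion}\label{s:comp}

For continuous paths $\gamma,\gamma'$ on $[0,\infty)$ and a constant $C_1$, define
\begin{equation}\label{cost}
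\mathcal R(\gamma,\gamma')=\sup_{t_-\le t\le2}\bigg(|\gamma_{h+t}-\gamma'_{h+t}|-C_1h\eps\int_{t\wedge t_+}^{t_+}\frac{|\gamma'_{h+s}-\gamma'_0|^2+s}{s^3}\dd s\bigg)^{\!+}.
\end{equation}
Along a typical diffusion path the subtracted term is at most of order $h\eps/t$. The next proposition says that the effect of one replacement decays at this rate.

\begin{proposition}\label{p:step}
There is a constant $C_1$ such that, for every starting point $x$ and every law of $\xi_1$ satisfying \eqref{norm}, the paths $Z^1$ and $Z^0$ can be coupled so that
$$\|\mathcal R(Z^1,Z^0)\|_q\le C'h\eps\ell .$$
\end{proposition}

Between $t_+$ and $t_-$ the two paths are run backwards with the same noise, see Subsection \ref{s:pstep}. Gluing these couplings for $k=1,\dots,N$ gives the following result, which is proved in Subsection \ref{s:pcomp}.

\begin{theorem}\label{t:comp}
Let $K\eps\ell\le1$ and $1\le N\le n$. There are a coupling of $\bar X$ and $Y$ on $[0,Nh]$ and a random variable $R\ge0$ such that
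$$
\|R\|_q\le C'Nh\,\eps\ell,\qquad
\PP\Big(\sup_{t\le Nh}|\bar X_t-Y_t|>2R+C'\eps\ell\Big)\le C'n^{-q}.
$$
Moreover, $\W_q(\bar X,Y)\le C'\tau n^{-1/2}\ln n$.
\end{theorem}

\section{Proofs}

\subsection{Some bounds}\label{s:bounds}

We use Burkholder's inequality \cite{Bur}: for martingale differences $m_j$ and $q\ge2$,
\begin{equation}\label{burk}
\E\max_k\Big|\sum_{j\le k}m_j\Big|^q\le C\,\E\Big(\sum_j\E[|m_j|^2\mid\F_{j-1}]\Big)^{q/2}+C\sum_j\E|m_j|^q .
\end{equation}
We also use two facts about couplings on Polish spaces. Couplings of consecutive members of a finite sequence of laws can be glued into one joint law \cite[Chapter 1]{Vil}. For a continuous non-negative cost, an optimal coupling can be chosen as a measurable function of the marginals \cite[Corollary 5.22]{Vil}.

Let $\Delta=Z^1_h-x$ and $\Delta'=Z^0_h-x$ be the first steps of the chain and of the diffusion from $x$. By (A1), \eqref{norm} and $\tau\ge1$, there is $c_0>0$ such that
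\begin{equation}\label{mom}
\E\Delta=hb(x)+O(h^{3/2}),\quad \E\Delta\Delta^\top=ha(x)+O(h^{3/2}),\quad
\E|\Delta|^2e^{c_0|\Delta|/\eps}\le Ch .
\end{equation}
The same holds for $\Delta'$, since the coefficients are Lipschitz and $\Delta'/\sqrt h$ has Gaussian tails.

The next three lemmas are proved in Subsection \ref{s:pbounds}.

\begin{lemma}\label{l:mod}
Let $Z$ be a hybrid path and let $u\ge0$ be a multiple of $h$. With probability at least $1-Cn^{1-cA}$,
$$\sup_{0\le v\le2t}|Z_{u+v}-Z_u|\le r_t\qquad\text{for all }t\in[t_-,2].$$
\end{lemma}

\begin{lemma}\label{l:energy}
With probability at least $1-Cn^{3-cA}$ we have, for all $v\in[0,2]$,
$$
\mathcal E(v):=\sum_{i\ge1:\ ih\le v-h}h\int_{(v-ih)\wedge1}^1\frac{|Y_{ih+s}-Y_{(i-1)h}|^2}{s^3}\dd s\le A\ell .
$$
\end{lemma}

Lemma \ref{l:mod} alone would only give a bound of order $\ell^2$ for such sums. Lemma \ref{l:energy} plays the role of the summation over dyadic scales in \cite{KMT}. In the last lemma, $\W_q$ is the Wasserstein distance on $\R^d$.

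\begin{lemma}\label{l:conc}
Let $\pi,\pi'$ be positive $C^2$ probability densities on a closed ball, with $D^2\ln\pi'\le-\lambda I$ for some $\lambda>0$. Then $\W_q(\pi,\pi')\le\lambda^{-1}\|\nabla\ln(\pi/\pi')\|_{L^q(\pi)}$.
\end{lemma}

\subsection{Proof of Proposition \ref{p:red}}\label{s:pred}

Suppose that $\bar X$ is driven by martingale differences $\xi_j$ with bounded conditional moments of order $q$. Evaluating $X$ and $\bar X$ at time $(j-1)h$ in the $j$th term, we have
\begin{align*}
X_{kh}-\bar X_{kh}&=\sum_{j\le k}\big\{h[b(X)-b(\bar X)]+\sqrt h[\sigma(X)-\sigma(\bar X)]\xi_j\big\}+E_k,\\
E_k&=\sum_{j\le k}\big\{h[b_j-b(X)]+\sqrt h[\zeta_j-\sigma(X)\xi_j]\big\}.
\end{align*}
Inequality \eqref{burk} and Gronwall's lemma give $\|\sup_{t\le1}|X_t-\bar X_t|\|_q\le C\|\max_k|E_k|\|_q$. Recall also that the square root is Lipschitz on symmetric matrices bounded below by $(4\Lambda)^{-1}I$.

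For (i) take $\xi_j=a_j^{-1/2}\zeta_j$. Then \eqref{norm} holds with a constant $\tau$. We have $\zeta_j-\sigma(X)\xi_j=(a_j^{1/2}-\sigma(X))\xi_j$, so \eqref{burk} gives $\|\max_k|E_k|\|_q\le C\delta$.

For (ii) put $T=n^{1/p}$. Let $\zeta'_j$ be $\zeta_j1_{\{|\zeta_j|\le T\}}$ minus its conditional mean. Its conditional covariance $a'_j$ satisfies $|a'_j-a_j|\le CT^{2-p}$. For large $n$ we can therefore define $\xi_j=(a'_j)^{-1/2}\zeta'_j$. Then $|\xi_j|\le C_2T$ for a constant $C_2$, and the conditional moment of order $p$ of $\xi_j$ is bounded.

Take $\tau=C_2T/((1-2/p)\ell)$, which lies in $[1,C_2T]$ for large $n$. The function $u^{2-p}e^{u/\tau}$ is log-convex, and it is bounded by $C$ at $u=\tau$ and at $u=C_2T$. Hence $u^2e^{u/\tau}\le C(u^2+u^p)$ on $[0,C_2T]$, which proves \eqref{norm}. Finally,
$$\zeta_j-\sigma(X)\xi_j=(\zeta_j-\zeta'_j)+\big((a'_j)^{1/2}-\sigma(X)\big)\xi_j .$$
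The first term has conditional second moment at most $CT^{2-p}$ and bounded moment of order $p$. So \eqref{burk} yields
$$\|\max_k|E_k|\|_p\le C\big(\delta+T^{2-p}+T^{1-p/2}+n^{1/p}\sqrt h\big)\le C(\delta+n^{1/p-1/2}).\eqno\square$$

\subsection{Proof of Lemma \ref{l:heat}}\label{s:pheat}

Let $\varrho$ be the Riemannian distance of the metric $a^{-1}$. It is comparable to the Euclidean distance. Put $S=\varrho^2/2$. By (A1), the inverse function theorem applies to the exponential map uniformly in the base point. So there is $\kappa_1>0$ such that points with $|x-y|\le\kappa_1$ are joined by a unique minimal geodesic $(x_\theta)_{0\le\theta\le1}$ from $y$ to $x$, and $x_\theta$ and $S$ have bounded derivatives of all orders there. With gradients taken in the first variable, we have the standard identities
$$
\tfrac12\langle a\nabla S,\nabla S\rangle=S,\qquad (a\nabla S)(x_\theta,y)=\theta\dot x_\theta ,
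$$
and $S=\tfrac12\langle a(y)^{-1}(x-y),x-y\rangle+O(|x-y|^3)$. In particular $LS(y,y)=d/2$.

For $G_t=(2\pi t)^{-d/2}e^{-S/t}$ and smooth $u$, these identities give
$$
(\partial_t-L)(G_tt^ju)=G_tt^{j-1}\big[\langle a\nabla S,\nabla u\rangle+(LS-\tfrac d2+j)u\big]-G_tt^jLu .
$$
Define
\begin{align*}
u_0(x,y)&=(\det a(y))^{-1/2}\exp\Big(-\int_0^1\big(LS(x_\theta,y)-\tfrac d2\big)\frac{\mathrm d\theta}\theta\Big),\\
u_j(x,y)&=u_0(x,y)\int_0^1\theta^{j-1}\frac{Lu_{j-1}}{u_0}(x_\theta,y)\dd\theta,\qquad j\ge1 .
\end{align*}
These functions and their derivatives are bounded, and $u_0\ge c$. For $u=u_j$ the square bracket above equals $Lu_{j-1}$, and it vanishes for $j=0$.

Let $\chi$ be a smooth cut-off function, equal to one near $0$ and supported in the ball of radius $\kappa_1$. Put
$$\tilde p_t(x,y)=\chi(x-y)\,G_t(x,y)\sum_{j=0}^{d+12}t^ju_j(x,y).$$
Choose $\kappa_2>0$ such that $\chi(x-y)=1$ when $\varrho(x,y)\le2\kappa_2$, and let $\bar\varrho=\varrho\wedge\kappa_2$, which is again a distance. The defect $H$ consists of $\chi G_tt^{d+12}Lu_{d+12}$ and of terms supported in $\{\varrho\ge2\kappa_2\}$. Each spatial derivative costs at most a factor $C/t$. Hence, for $t\le1$ and $|\alpha|\le4$,
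\begin{equation}\label{Hbound}
|D^\alpha_{x,y}H_t(x,y)|\le Ct^8e^{-\bar\varrho(x,y)^2/2t},
\end{equation}
and $H_t(x,y)=0$ for $|x-y|>\kappa_1$. The triangle inequality implies
$$\frac{\bar\varrho(x,z)^2}s+\frac{\bar\varrho(z,y)^2}{t-s}\ge\frac{\bar\varrho(x,y)^2}t .$$
So $H^{\otimes m}$ satisfies \eqref{Hbound} with constant $C^m/(m-1)!$. Here derivatives in $x$ fall on the first factor and derivatives in $y$ on the last. Thus $\Phi=\sum_{m\ge1}H^{\otimes m}$ satisfies \eqref{Hbound} too.

For smooth compactly supported $f$, the functions $\int\tilde p_t(\cdot,y)f(y)\dd y$ tend to $f$ uniformly as $t\to0$. It\^o's formula therefore gives $p=\tilde p+p\otimes H$ as an identity between operators. Iteration gives \eqref{series}, that is, $p=\tilde p+\tilde p\otimes\Phi$.

To estimate the last term, substitute $z=x+w$ in the convolution. For fixed $w$, all $x$-derivatives of $S(x,x+w)$ are $O(|w|^2)$. With $v=\varrho(x,x+w)$, the $x$-derivatives of $\tilde p_s(x,x+w)$ up to order four are thus bounded by $Cs^{-d/2}(1+v^2/s)^4e^{-v^2/2s}$. With $\lambda=\bar\varrho(x,y)$ we have $\bar\varrho(x+w,y)\ge(\lambda-v)^+$, and completing the square shows that
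$$\frac{v^2}s+\frac{((\lambda-v)^+)^2}{t-s}\ge\frac{\lambda^2}t+\frac{(v-s\lambda/t)^2}s .$$
Moreover,
$$\int s^{-d/2}(1+v^2/s)^4e^{-(v-s\lambda/t)^2/2s}\dd w\le C(1+\sqrt s\,\lambda/t)^{d+8}\le Ct^{-d/2-4}.$$
It follows that $|D^\alpha(\tilde p\otimes\Phi)_t|\le Ct^{5-d/2}e^{-\bar\varrho^2/2t}$ for $|\alpha|\le4$. This gives the continuity of $p$ and the global bounds.

On $\{\varrho<\kappa_2\}$ it also shows that $p_t/G_t=u_0+O(t)$, together with four derivatives. For small $t$ we conclude that $\psi_t=S+t\omega_t$, where $\omega_t$ and its derivatives up to order four are bounded. The stated properties of $\psi_t$ follow from those of $S$. Positivity extends from a neighbourhood of the diagonal by the Chapman--Kolmogorov equation. \hfill$\square$

\subsection{Proof of Proposition \ref{p:llt}}\label{s:pllt}

Put $g(z,y)=p_t(x+z,y)/p_t(x,y)$ and
$$\rho(y)=\E g(\Delta,y)=\frac{\mu_t(y)}{p_t(x,y)},\qquad \rho'(y)=\E g(\Delta',y)=\frac{\mu'_t(y)}{p_t(x,y)} .$$
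We have to bound $\nabla\ln\rho-\nabla\ln\rho'$. Let $w=(|y-x|+\sqrt t)/t$. Then $w^2\ge1/t\ge1$, and $\eps w\le2\sqrt{A/K}\le1$ by \eqref{scales}.

Suppose first that $|z|\le r_t$. For $K$ large, Lemma \ref{l:heat} applies and $g=e^\varphi$ with
$$\varphi(z,y)=\big(\psi_t(x,y)-\psi_t(x+z,y)\big)/t .$$
The derivatives of $\varphi$ of orders two to four are bounded by $C/t\le Cw^2$. Using $\varphi(0,\cdot)=0$ and \eqref{scales}, we also find
$$
|\varphi|\le\frac{Cr_t|z|}t\le\frac{c_0|z|}{4\eps},\qquad
|\nabla_z\varphi|\le Cw\Big(1+\frac{|z|}\eps\Big),\qquad
|\nabla_y\varphi|\le\frac{C|z|}t\le\frac C{tw}\,\frac{|z|}\eps .
$$
We differentiate $g=e^\varphi$ and $\nabla_yg=g\nabla_y\varphi$, and absorb powers of $|z|/\eps$ into the exponential. For $0\le m\le3$ this gives
\begin{equation}\label{gder}
|D_z^mg|\le Cw^me^{c_0|z|/2\eps},\qquad |D_z^m\nabla_yg|\le\frac{Cw^{m-1}}t\,e^{c_0|z|/2\eps}.
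\end{equation}

For arbitrary $z$ we use the global bounds of Lemma \ref{l:heat}. Since $p_t(x,y)\ge ct^{-d/2}n^{-CA}$ and $t\ge h$, they give $|g|+|\nabla_yg|\le Cn^{CA}$. On the other hand, by \eqref{mom} and \eqref{scales},
$$\E\big[(1+|\Delta|^2)1_{\{|\Delta|>r_t\}}\big]\le Ce^{-c_0r_t/\eps}\le Cn^{-c_0\sqrt{AK}} .$$
For $K$ large, the event $\{|\Delta|>r_t\}$ therefore contributes $O(n^{-2})$ to the expectations of $g$, of $\nabla_yg$, and of their Taylor polynomials of degree two at $z=0$. The same holds for $\Delta'$. Note that $n^{-2}\le h^{3/2}\le h\eps$.

We now apply Taylor's formula at $z=0$, where $g=1$ and $\nabla_yg=0$. By \eqref{mom}, the first two moments of $\Delta$ and $\Delta'$ are $O(h)$ and differ by $O(h\eps)$. Also $\E|\Delta|^3e^{c_0|\Delta|/2\eps}\le Ch\eps$, and likewise for $\Delta'$. With \eqref{gder} we obtain
\begin{align*}
|\rho-1|+|\rho'-1|&\le Chw^2, & |\rho-\rho'|&\le Ch\eps w^3,\\
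|\nabla\rho'|&\le Chw/t, & |\nabla\rho-\nabla\rho'|&\le Ch\eps w^2/t .
\end{align*}
Since $hw^2\le4A/K$, both $\rho$ and $\rho'$ are at least $1/2$ for $K$ large. Hence
$$
|\nabla\ln\rho-\nabla\ln\rho'|\le2|\nabla\rho-\nabla\rho'|+4|\nabla\rho'|\,|\rho-\rho'|\le Ch\eps w^2/t .
$$
This is the claim. \hfill$\square$

\subsection{Proof of Proposition \ref{p:step}}\label{s:pstep}

Write $V_t=Z^1_{h+t}$ and $V'_t=Z^0_{h+t}$. Both are diffusions with generator $L$. By Lemma \ref{l:mod}, under any coupling, the event
\begin{equation}\label{tube}
|V_t-x|\le r_t\ \text{ and }\ |V'_t-x|\le r_t\quad\text{for all }t\in[t_-,t_+]
\end{equation}
fails with probability at most $Cn^{1-cA}$.

\medskip
\emph{Step 1: coupling at time $t_+$.} Let $\pi$ and $\pi'$ be the laws $\mu_{t_+}$ and $\mu'_{t_+}$ conditioned on the ball $\{|y-x|\le r_{t_+}\}$. For $K$ large, Lemma \ref{l:heat} gives $D^2\ln\pi'\le-(c/t_+)I$. We have $\|V_{t_+}-x\|_{2q}\le C(\eps+\sqrt{t_+})\le C\sqrt{t_+}$, and conditioning on the ball does not increase this norm. Lemma \ref{l:conc} and Proposition \ref{p:llt} now give $\W_q(\pi,\pi')\le Ch\eps/t_+$.

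To couple $\mu_{t_+}$ with $\pi$, resample from $\pi$ whenever the point falls outside the ball. By the Cauchy--Schwarz inequality, the $L^q$ cost is at most $Cn^{(1-cA)/2q}\le Cn^{-2}$ for $A$ large. The same applies to $\mu'_{t_+}$ and $\pi'$. So we can choose $(V_{t_+},V'_{t_+})$ with
$$\|V_{t_+}-V'_{t_+}\|_q\le Ch\eps/t_+=CKh\eps\ell .$$

\emph{Step 2: later times.} From $t_+$ on, we solve the equation in \eqref{sde} for both processes with one new Brownian motion. As the coefficients are Lipschitz,
\begin{equation}\label{forward}
\Big\|\sup_{t_+\le t\le2}|V_t-V'_t|\Big\|_q\le CKh\eps\ell .
\end{equation}

\emph{Step 3: earlier times.} We use the theorem of Haussmann and Pardoux \cite[Theorem 2.1]{HP}. It applies to a diffusion with Lipschitz coefficients whose marginal densities $\mu_t$ and their gradients are locally square integrable in $(t,y)$. It states that the time-reversed process solves the martingale problem with diffusion matrix $a$ and drift
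$$\hat b(t,y)=-b(y)+\operatorname{div}a(y)+a(y)\nabla\ln\mu_t(y),$$
where $t$ is the original time. Define $\hat b'$ in the same way from $\mu'_t$.

By Lemma \ref{l:heat} the hypothesis holds, and both drifts are locally bounded and locally Lipschitz in $y$, uniformly in $t\in[t_-,t_+]$. The reversed equations therefore have pathwise uniqueness and uniqueness in law. When started from $\mu_{t_+}$ and $\mu'_{t_+}$ they do not explode, because the reversed paths are solutions.

We solve them from $V_{t_+}$ and $V'_{t_+}$ down to time $t_-$, with one Brownian motion $B$ that is independent of the variables used so far. The past and the future of a Markov process are independent given the present, so $V$ and $V'$ have the correct laws on $[t_-,\infty)$. The pieces of $Z^1$ and $Z^0$ on $[0,h+t_-]$ are then drawn from their conditional laws.

\medskip
\emph{Step 4: the distance between the reversed paths.} Put $s=t_+-t$ and $U_s=V_t-V'_t$. Then
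$$
\mathrm dU_s=(J_sU_s+f_s)\dd s+\sum_{i=1}^d\Gamma^i_sU_s\dd B^i_s,\qquad
f_s=a(V_t)\nabla\ln\frac{\mu_t}{\mu'_t}(V_t).
$$
Here $J_s$ and $\Gamma^i_s$ are the averages, over the segment from $V'_t$ to $V_t$, of the Jacobians of $\hat b'(t,\cdot)$ and of the $i$th column of $\sigma$. Let $\Psi$ be the invertible matrix solution of $\mathrm d\Psi=\sum_i\Gamma^i\Psi\dd B^i$ with $\Psi_0=I$. By variation of constants, $\eta=\Psi^{-1}U$ is absolutely continuous and
$$\dot\eta=\Psi^{-1}J\Psi\eta+\Psi^{-1}f .$$

The matrices $\Gamma^i$ are bounded. The exponential martingale inequality, applied to the entries of $\Psi$ stopped when $|\Psi-I|$ reaches $1/2$, gives
$$\PP\Big(\sup_{s\le t_+-t_-}|\Psi_s-I|\ge\tfrac12\Big)\le Ce^{-c/t_+}=Cn^{-cK}.$$
Let $\mathcal G$ be the event that \eqref{tube} holds and $|\Psi-I|<1/2$ throughout. On $\mathcal G$, Lemma \ref{l:heat} and $\nabla\ln\mu'_t=-\nabla_y\psi_{t+h}(x,\cdot)/(t+h)$ show that
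$$|tJ_s+I|\le C(r_t+t+h/t)\le\tfrac16$$
for $K$ large. Since $|\Psi|\,|\Psi^{-1}|\le3$, it follows that for almost all $s$
\begin{equation}\label{ode}
\frac{\mathrm d}{\mathrm ds}|\eta_s|\le-\frac{|\eta_s|}{2t}+2|f_s| .
\end{equation}
On $\mathcal G$ we also have $|V_t-x|^2\le|V'_t-x|^2+2r_t|U_s|$. By \eqref{scales}, $h\eps r_t/t^3\le1/(Kt)$. Proposition \ref{p:llt} therefore gives
$$|f_s|\le Ch\eps\,\frac{|V'_t-x|^2+t}{t^3}+\frac{C|\eta_s|}{Kt}.$$
For $K$ large, the last term is absorbed by the negative term in \eqref{ode}. Integrating, we find a constant $C_1$ such that on $\mathcal G$, for $t_-\le t\le t_+$,
$$|V_t-V'_t|\le\tfrac32|V_{t_+}-V'_{t_+}|+C_1h\eps\int_t^{t_+}\frac{|V'_u-x|^2+u}{u^3}\dd u .$$
Thus $\mathcal R(Z^1,Z^0)\le\frac32\sup_{t_+\le t\le2}|V_t-V'_t|$ on $\mathcal G$, and \eqref{forward} applies.

Off $\mathcal G$ we use $\mathcal R\le\sup_{t\le2}|V_t-V'_t|$, whose $L^{2q}$ norm is bounded. This contributes at most $C(n^{1-cA}+n^{-cK})^{1/2q}\le Cn^{-2}$ to the $L^q$ norm. \hfill$\square$

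\subsection{Proof of Theorem \ref{t:comp}}\label{s:pcomp}

\emph{The coupling.} Fix $k\le N$. The paths $Z^k$ and $Z^{k-1}$ have the same law on $[0,(k-1)h]$, and we let them coincide there. Given this common piece, the law of $\xi_k$ satisfies \eqref{norm} by the tower property. We couple the two continuations optimally for the continuous cost $\mathcal R^q$, measurably in the common piece. By Proposition \ref{p:step},
$$R_k=\mathcal R\big(Z^k_{(k-1)h+\cdot},Z^{k-1}_{(k-1)h+\cdot}\big)\qquad\text{satisfies}\qquad\|R_k\|_q\le C'h\eps\ell .$$
We glue these couplings and put $Y=Z^0$ and $R=\sum_{k\le N}R_k$. The bound for $\|R\|_q$ is then clear. On $[0,Nh]$ the path $Z^N$ has the law of $\bar X$. For $j<k$, the paths $Z^j$ and $Z^k$ coincide on $[0,jh]$.

Consider the event on which the conclusion of Lemma \ref{l:energy} holds, and that of Lemma \ref{l:mod} holds for $Z^0,\dots,Z^N$ and all grid points $u\le2$. Its complement has probability at most $Cn^{3-cA}$, which is at most $Cn^{-q}$ for $A$ large. From now on we argue pathwise on this event.

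\medskip
\emph{The induction.} With a constant $K'$ to be chosen, define the random numbers
$$\Theta=2R+K'\eps\ell,\qquad t_*=32C_1\eps\Theta .$$
We take $K'\ge K/(32C_1)$, so that $t_*\ge t_-\ge h$. We claim that
\begin{equation}\label{claim}
\sup_{v\le2}|Z^k_v-Y_v|\le\Theta,\qquad 0\le k\le N .
\end{equation}
This is trivial for $k=0$. Suppose that it holds for all indices smaller than $k$, and fix $v\in[0,2]$. Let $j$ be the largest index in $\{1,\dots,k\}$ with $jh\le v-t_*$, and put $j=0$ if there is none.

We first treat the replacements with indices above $j$, all at once. If $j<k$, then $0\le v-jh\le2t_*$, and $Z^k$ and $Z^j$ coincide at time $jh$. Lemma \ref{l:mod}, with $t=t_*\wedge2$, gives
\begin{equation}\label{near}
|Z^k_v-Z^j_v|\le2r_{t_*}\le C\sqrt{A\eps\ell\,\Theta}.
\end{equation}
For $j=k$ this bound is trivial.

For $1\le i\le j$ we have $t_*\le v-ih\le2$, so \eqref{cost} bounds $|Z^i_v-Z^{i-1}_v|$. For $s\le t_+$ we have $ih+s\le2$, and the induction hypothesis gives
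$$|Z^{i-1}_{ih+s}-Z^{i-1}_{(i-1)h}|^2\le2|Y_{ih+s}-Y_{(i-1)h}|^2+8\Theta^2 .$$
Summing over $i$, we obtain
\begin{align*}
|Z^j_v-Y_v|&\le R+C_1\eps\bigg(2\mathcal E(v)+4\Theta^2\sum_{i=1}^j\frac h{(v-ih)^2}+\sum_{i=1}^j\frac h{v-ih}\bigg)\\
&\le R+C_1\eps\Big(2A\ell+\frac{8\Theta^2}{t_*}+C\ell\Big)\le\frac\Theta2+\frac\Theta4+CA\eps\ell .
\end{align*}
We add \eqref{near} and use $\eps\ell\le\Theta/K'$. This gives
$$|Z^k_v-Y_v|\le\Theta\Big(\frac34+\frac{CA}{K'}+C\sqrt{A/K'}\Big)\le\Theta$$
for $K'$ large. So \eqref{claim} holds, and the case $k=N$ is the probability bound of the theorem.

For the last assertion take $N=n$. By \eqref{norm}, $\E|\xi_k|^{2q}\le C\tau^{2q-2}$. Since $\eps\le1$, inequality \eqref{burk} shows that $\|\sup_{t\le1}|\bar X_t-Y_t|\|_{2q}\le C$. The exceptional event therefore contributes at most $Cn^{-1/2}\le C\eps$ to the $L^q$ norm. \hfill$\square$

\subsection{Proofs of Proposition \ref{p:low} and of the corollaries}\label{s:rest}

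\begin{proof}[Proof of Proposition \ref{p:low}]
(i) We adapt the usual argument for random walks, which rests on the Erd\H os--R\'enyi law \cite{ER}. Let $m=\lceil c_1\ell\rceil$ and $t=mh$. In $m$ steps the chain moves by at most $r=Cm\sqrt h$, and we may assume that $r\ge\sqrt t$. By Lemma \ref{l:heat}, for large $n$ and every $x$,
$$\int_{2r\le|y-x|\le3r}p_t(x,y)\dd y\ge ce^{-Cm}\ge cn^{-1/2},$$
provided that $c_1$ is small. By the Markov property, with probability tending to one, $Y$ moves by at least $2r$ over one of the $\lfloor n/m\rfloor$ consecutive blocks of $m$ steps. On this event $\sup_{t\le1}|X_t-Y_t|\ge r/2$, under any coupling.

(ii) Take $b_k=b(X_{(k-1)h})$ and $\zeta_k=\sigma(X_{(k-1)h})\xi_k$, with i.i.d.\ $\xi_k$ defined as follows. A vector of independent random signs is multiplied by an independent factor. The factor equals $n^{1/p}/2$ with probability $1/n$, and otherwise equals the constant that makes its second moment one. The moments of order $p$ are bounded. With probability at least $1-e^{-1}$, the chain makes a step of length at least $cn^{1/p-1/2}$. With probability tending to one, all increments of $Y$ over grid intervals are at most $C\sqrt{h\ell}$. The claim follows.
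\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mart}]
Apply Theorem \ref{t:comp} with $b=0$, $a=I$, $q=2$, a constant $\tau$ and $n=N^2$, so that $\bar X_{kh}=M_k/N$. Markov's inequality gives $\PP(R>\eps\ell)\le C'N^{-2}$. After Brownian rescaling we obtain, for large $N$, a coupling with
$$\PP\Big(\max_{k\le N}|M_k-B_k|>C'\ln N\Big)\le C'N^{-2}.$$

Let $N_i=2^{2^i}$. Apply this bound to the increments of $M$ on the block $(N_i,N_{i+1}]$, conditionally on $M_1,\dots,M_{N_i}$. Choose the coupling measurably in these variables, as an optimal one for the continuous cost $1\wedge(\max_k|M_k-B_k|-C'\ln N)^+$ on the block. Draw the Brownian piece from its conditional law given $M_1,\dots,M_{N_{i+1}}$, using new independent randomness.

This piece is independent of $M_1,\dots,M_{N_i}$ and of the earlier pieces. So the pieces concatenate to a Brownian motion. By the Borel--Cantelli lemma, the error on block $i$ is $O(2^i)$ almost surely. For $N_i<k\le N_{i+1}$, the accumulated error is therefore $O(2^i)=O(\ln k)$.
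\end{proof}

\begin{proof}[Proof of Corollary \ref{c:loc}]
Choose $r$ with $\PP(\sup_{t\le1}|Y_t|>r)\le\eta/2$. Modify $b$ and $a$ outside the ball of radius $r+1$ so that (A1) holds. After its first exit from this ball, continue the chain as the Gaussian Euler scheme for the modified coefficients. Theorem \ref{t:main}(i) couples the modified processes. We glue to this coupling the original processes, each of which agrees with its modification until it leaves the ball. If $Y$ stays in the ball of radius $r$ and the modified processes are at distance less than one, then neither modification takes effect. Markov's inequality completes the proof.
\end{proof}

\subsection{Proofs of the lemmas of Subsection \ref{s:bounds}}\label{s:pbounds}

\begin{proof}[Proof of Lemma \ref{l:mod}]
Let $e$ be a unit vector and $1\le\theta\le c_0/\eps$. By \eqref{mom}, $\E\exp(\theta\langle e,\Delta\rangle)\le\exp(C\theta^2h)$. Hence
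$$\exp\big(\theta\langle e,Z_{u+v}-Z_u\rangle-C\theta^2v\big)$$
is a supermartingale, when $v$ runs through grid points during the chain part of $Z$ and through all times afterwards. On each linear piece, $\langle e,Z\rangle$ is maximal at an end point.

Fix $t\in[t_-,2]$ and take $\theta=c_1r_t/t$ with a small constant $c_1$. By \eqref{scales}, this value is admissible for $A$ and $K$ large. The maximal inequality, applied to the $2d$ signed coordinate vectors, gives
$$\PP\Big(\sup_{v\le4t}|Z_{u+v}-Z_u|>r_t\Big)\le2d\exp\big(-\theta r_t/\sqrt d+C\theta^2t\big)\le Cn^{-cA}.$$
A union bound over the $O(\ell)$ values $t=2^jt_-\le2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:energy}]
Rounding $v$ down to the grid does not decrease $\mathcal E(v)$, so let $v$ be a grid point. For $0\le m\le m_0=\lfloor\log_2n\rfloor+2$, let $O_m$ be the oscillation of $Y$ on $I_m=[v-2^mh,v+2^mh]\cap[0,\infty)$. For $2^mh\le s\le2^{m+1}h$, at most $2^{m+1}$ indices $i$ contribute to $\mathcal E(v)$, and for these both $ih+s$ and $(i-1)h$ lie in $I_{m+2}$. Therefore
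$$\mathcal E(v)\le C\sum_{m\le m_0}\frac{O_m^2}{2^mh}.$$

Put $I_{-1}=\{v\}$. Let $\omega_m^-$ and $\omega_m^+$ be the oscillations of $Y$ on the left and right parts of $I_m\setminus I_{m-1}$, divided by $\sqrt{2^mh}$. Then
$$\frac{O_m}{\sqrt{2^mh}}\le\sum_{j\le m}2^{(j-m)/2}(\omega_j^-+\omega_j^+).$$
Young's inequality for convolutions gives $\mathcal E(v)\le C\sum_{m\le m_0}\big((\omega_m^-)^2+(\omega_m^+)^2\big)$.

The underlying time intervals are disjoint and of bounded length. Since $b$ and $\sigma$ are bounded, each variable $\exp(c(\omega_m^\pm)^2)$ has conditional expectation at most $2$, given the path up to the beginning of its interval. Conditioning successively, we get $\E e^{c\mathcal E(v)}\le4^{m_0+1}\le Cn^2$. Markov's inequality and a union bound over the $2n+1$ grid points finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:conc}]
This is the standard synchronous coupling of Langevin diffusions. Let $\Xi$ solve $\mathrm d\Xi_u=\nabla\ln\pi(\Xi_u)\dd u+\sqrt2\dd B_u$ with normal reflection at the boundary of the ball. Equations of this kind have unique strong solutions in convex domains \cite{Tan}, and $\pi$ is an invariant law. Define $\Xi'$ from $\pi'$ with the same $B$, and start both processes in their invariant laws. By convexity of the ball, the reflection does not increase $|\Xi-\Xi'|$. The concavity assumption then yields
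$$|\Xi_u-\Xi'_u|\le e^{-\lambda u}|\Xi_0-\Xi'_0|+\int_0^ue^{-\lambda(u-v)}\Big|\nabla\ln\frac\pi{\pi'}(\Xi_v)\Big|\dd v .$$
Take $L^q$ norms and let $u\to\infty$.
\end{proof}

\end{document}
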